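\documentclass[leqno,12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{\indent\sc Theorem}[section]
\newtheorem{lemma}[thm]{\indent\sc Lemma}
\newtheorem{cor}[thm]{\indent\sc Corollary}
\newtheorem{prop}[thm]{\indent\sc Proposition}

\theoremstyle{definition}
\newtheorem{defi}[thm]{\indent\sc Definition}
\newtheorem{rem}[thm]{\indent\sc Remark}
\newtheorem{ex}[thm]{\indent\sc Example}
\newtheorem{con}[thm]{\indent\sc Construction}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\P{\mathbb P}
\def\O{\mathcal O}
\def\phi{\varphi}
\def\eps{\varepsilon}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Products of ample linear systems on toric varieties]
{Products of ample linear systems on smooth toric varieties
and Oda's question}
\author{Claude}
\date{Autonomous unpublished manuscript}

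\maketitle

\begin{abstract}
We show that for every $d$ there is a number $\kappa(d)$ such that
on any smooth projective toric variety of dimension $d$ the product
of any $k\geq\kappa(d)$ complete ample linear systems is complete.
The linear systems may all be different. Thus Oda's question on the
multiplication of sections has a positive answer as soon as the number
of ample factors exceeds a bound that depends only on the dimension.
We apply this to the equations of toric varieties in products of
projective spaces and to products of integrally closed monomial ideals.
\end{abstract}

\section*{Introduction}

Let $X$ be a smooth projective toric variety of dimension $d$ over a
field and let $M$ be the character lattice of its torus. Ample line
bundles $L_1,\ldots,L_k$ on $X$ correspond to lattice polytopes
$P_1,\ldots,P_k\subset M_\R$ whose normal fan is the fan of $X$.
The multiplication map
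\[
\mu\colon\;H^0(X,L_1)\otimes\cdots\otimes H^0(X,L_k)\;\to\;
H^0(X,L_1\otimes\cdots\otimes L_k)
\]
is surjective if and only if every lattice point of $P_1+\cdots+P_k$
is a sum of lattice points of the summands. Oda \cite{Od97} asked about
the surjectivity of such maps for two factors. The assertion that $\mu$
is always surjective for $L_1=\cdots=L_k$, i.e.\ that ample line bundles
on $X$ are projectively normal, is known as {\sl Oda's conjecture}.
A companion conjecture of B{\o}gvad predicts that the ideals of the
corresponding embeddings are generated by quadrics; see \cite{HHu26} for
a recent account of both problems.

For surfaces $\mu$ is surjective by a theorem of Fakhruddin \cite{Fa02}
(see also \cite{HNPS08}). Oda's conjecture for threefolds has recently
been settled, with a proof due to Micha{\l}ek and a shorter one by Curtis
and Liu \cite{CL26}. In higher dimensions there are results for special
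varieties, such as the anticanonically embedded Fano varieties of small
dimension treated by Corey and Payne \cite{CP26}, and results for
sufficiently positive line bundles. The power $L^a$ of an ample line
bundle is projectively normal for $a\geq d-1$ by \cite{EW91},
\cite{BGT97}. This was extended to syzygies and to several line bundles
by Hering, Schenck and Smith \cite{HSS06}, and to polytopes with long
edges by Gubeladze \cite{Gu12} and Haase-Hofmann \cite{HH17}. These
results do not use smoothness, and they do not split a section into
sections of the given bundles $L_i$. For a single ample line bundle,
$\mu$ is surjective for all large $k$, and Tran \cite{Tr17} gave a bound
for $k$ in terms of the size and the number of vertices of the polytope.

Our starting point was the paper \cite{BB11} of Batyrev and Blume, who
describe the toric variety $X(R)$ of the Weyl chambers of a root system
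by multihomogeneous equations of degree three in a product of projective
lines, and who determine the ample cone of the Losev-Manin space $X(A_n)$
from its primitive collections. The degree of their equations does not
grow with the number of factors. One may ask to what extent the
embeddings of an arbitrary smooth toric variety into products of
projective spaces behave uniformly, and this leads to the map $\mu$ for
many different line bundles.

The main result of the present paper, Theorem \ref{thm:main}, is that
{\sl $\mu$ is surjective whenever $k\geq\kappa(d)$, where $\kappa(d)$
depends only on the dimension $d$}. No line bundle is replaced by a power,
and nothing is assumed about the Picard number of $X$ or about the
relative sizes of the $L_i$. The statement does not reduce to the case of
one line bundle by passing to $\P(L_1\oplus\cdots\oplus L_k)$, because
the dimension of this variety grows with $k$. It fails for nef line
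bundles, and by examples of Beck, Delgado, Gubeladze and Micha{\l}ek
\cite{BDGM15} it fails for very ample line bundles on singular toric
threefolds.

It follows that the multihomogeneous ideal of $X$, embedded by any number
of ample line bundles, has Castelnuovo-Mumford regularity at most
$\kappa(d)+1$. It also follows that the regularity of a linearly normal
smooth toric variety is bounded in terms of the regularity of its
structure sheaf alone, whatever its dimension. Our bound is effective but
large, $\kappa(d)\leq(2d)^{O(d^3)}$. We do not decide whether two ample
factors always suffice, so the conjectures of Oda and B{\o}gvad themselves
are not proved here.

\medskip

{\bf Outline of the paper.}
Section \ref{sec:points} contains the facts about lattice points of
smooth polytopes on which the proof rests. We show that a lattice point
of $P_1+\cdots+P_k$ close to a facet can be moved onto that facet. For a
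point of a smooth polytope that keeps some distance from all facets, we
show that it is a convex combination of lattice points on which a given
nonnegative affine function is not much larger.

In Section \ref{sec:centred} we write a point of $P_1+\cdots+P_k$ as a sum
of barycentres of exponential measures on the $P_l$. This singles out a
cap in each polytope. We then replace the barycentres by lattice points,
with a total error that is controlled by the cap of a single summand and
does not grow with $k$.

In Section \ref{sec:mult} we remove this error by a pigeonhole argument
and prove the main theorem by induction on the dimension. The
applications are given in Subsection \ref{subsec:appl}.

\medskip
\section{Lattice points of smooth polytopes}
\label{sec:points}

\subsection{Ample and nef polytopes}
Let $M$ and $N$ be dual lattices of rank $d\geq1$ and let $\Sigma$ be the
fan in $N_\R$ of a smooth projective toric variety $X$. For a ray $\rho$
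of $\Sigma$ we write $v_\rho$ for its primitive generator and $D_\rho$ for
the corresponding prime divisor. We refer to \cite{CLS} for the standard
facts recalled here.

\begin{defi}
A {\sl nef} (resp.\ {\sl ample}) {\sl polytope} is a polytope
\[
P_D=\{x\in M_\R;\;s_\rho(x)\geq0\;\textit{for all}\;\rho\},
\qquad s_\rho(x)=\langle x,v_\rho\rangle+a_\rho\,,
\]
where $D=\sum_\rho a_\rho D_\rho$ is a nef (resp.\ ample) divisor with
integer coefficients. The symbol $s_\rho(x)$ always refers to the polytope
of which $x$ is regarded as a point. A lattice point of $P_1+\cdots+P_k$
is called {\sl decomposable} if it belongs to
$(P_1\cap M)+\cdots+(P_k\cap M)$.
\end{defi}

A nef polytope is a lattice polytope whose inner normal fan is refined by
$\Sigma$, and every $s_\rho$ has minimum $0$ on it. For nef divisors we
have $P_{D+D'}=P_D+P_{D'}$. The normal fan of an ample polytope equals
$\Sigma$, so the primitive edge vectors at each vertex form a basis of $M$.
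Its facet $\{s_\rho=0\}$ is, up to translation, an ample polytope for the
smooth projective toric variety $D_\rho$. For a polytope $Q$ and
$\gamma\in N_\R$ we denote by $Q^\gamma$ the face on which $\gamma$ is
minimal.

The following lemma is due to Musta\c{t}\u{a} \cite{Mu02}.

\begin{lemma}\label{le:nef}
If $D$ is ample, then $D-D_\rho$ is nef for every ray $\rho$.
\end{lemma}
\begin{proof}
Let $\phi$ be the piecewise linear function on $\Sigma$ whose values at
the ray generators are the coefficients of $D$. By Batyrev's criterion
(\cite{Ba91}, \cite[Thm.\ 6.4.9]{CLS}), $D$ is nef (resp.\ ample) if and
only if the integer
\[
\phi(w_1)+\cdots+\phi(w_j)-\phi(w_1+\cdots+w_j)
\]
is nonnegative (resp.\ positive) for every primitive collection
$\{w_1,\ldots,w_j\}$. Passing to $D-D_\rho$ lowers the sum of the
$\phi(w_i)$ by at most one and does not increase $\phi$ anywhere.
\end{proof}

\subsection{Covering by translates and points near a facet}
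The next lemma is a statement of the kind called convex normality in
\cite{Gu12}, \cite{HH17}. For us it is essential that the edges of $R$
need not be long compared with those of $Q$.

\begin{lemma}\label{le:cover}
Let $Q$ be a lattice polytope and let $R$ be a polytope of dimension $n$
whose normal fan refines that of $Q$. Assume that all edges of $R$ have
rational direction and lattice length at least $1$. Then
\[
Q+aR\;=\;(Q\cap M)+aR\qquad\textit{for all real}\;\;a\geq n^4.
\]
\end{lemma}
\begin{proof}
We use induction on $n$; for $n=0$ the polytope $Q$ is a lattice point.
We may assume that $a=n^4$ and, after translating and passing to a
sublattice, that $M$ has rank $n$.

First, every $q\in Q$ differs from some $y\in Q\cap M$ by an element of
$\frac{n(n+1)}4(R-R)$. Indeed, each edge of $Q$ is parallel to an edge of
$R$, so its primitive vector lies in $R-R$. If $q$ lies in a face $F$ of
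dimension $j\geq1$, take a vertex of $F$ as origin, express $q$ in terms
of $j$ linearly independent primitive edge vectors of $F$, and round the
coefficients. This gives a lattice point $y'$ in the affine hull of $F$
with $q-y'\in\frac j2(R-R)$. If $y'\in F$ we stop. Otherwise we repeat
the argument with the point at which the segment from $q$ to $y'$ leaves
$F$; this point lies in a face of smaller dimension.

Now put $a'=(n-1)^4$, $b=a-a'\geq n^3$ and $T=Q+a'R$, and let
$x\in Q+aR=T+bR$. Then $x-bR$ meets $T$. If it meets the boundary of $T$,
then $x\in Q^\gamma+a'R^\gamma+bR$ for some $\gamma\neq0$, and we apply
the induction hypothesis to $Q^\gamma$ and $R^\gamma$.

Otherwise $x-bR\subseteq T$. Let $c$ be the centroid of $R$. It satisfies
$c-R\subseteq n(R-c)$ and hence $R-R\subseteq(n+1)(R-c)$. Write
$x-bc=q+a'r$ with $q\in Q$, $r\in R$, and choose $y$ for $q$ as above.
Since $n(n+1)^2/4\leq n^3\leq b$, we have $q-y\in b(R-c)$, and therefore
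$x-y=a'r+bc+(q-y)\in aR$.
\end{proof}

The lemma applies with $n=d$ if $Q$ is a nef polytope and $R$ is a convex
combination, in the sense of Minkowski sums, of ample polytopes.

\begin{prop}\label{prop:facet}
Let $P_1,\ldots,P_k$ be ample polytopes, let $\rho$ be a ray and let
$F_l\subset P_l$ be the facet corresponding to $\rho$. If $m$ is a lattice
point of $P_1+\cdots+P_k$ with $t:=s_\rho(m)\leq k-d^4$, then there are
$y_l\in P_l\cap M$ for $l=1,\ldots,t$ such that
\[
m-y_1-\cdots-y_t\;\in\;F_{t+1}+\cdots+F_k\,.
\]
\end{prop}
\begin{proof}
By Lemma \ref{le:nef} the polytopes $P_l'=\{x\in P_l;\;s_\rho(x)\geq1\}$
are nef, and $P_1'+\cdots+P_t'+P_{t+1}+\cdots+P_k$ is the part of
$P_1+\cdots+P_k$ on which $s_\rho\geq t$. The point $m$ lies on the face
of this polytope on which $v_\rho$ is minimal. Thus
\[
m\;\in\;Q_1+\cdots+Q_t+(k-t)R\,,
\]
where $Q_l=(P_l')^{v_\rho}$ and $R$ is the average of
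$F_{t+1},\ldots,F_k$. The $Q_l$ are lattice polytopes whose normal fans
are refined by that of $R$. By Lemma \ref{le:cover} we can replace them
one after the other by $Q_l\cap M$.
\end{proof}

\subsection{Convex hulls of lattice points of bounded height}
In a general lattice polytope, a representation of a point as a convex
combination of lattice points may have to involve very distant lattice
points with very small weights. Smoothness prevents this away from the
boundary.

\begin{prop}\label{prop:hull}
Let $P$ be an ample polytope, let $0<\eta\leq1$ and let $z\in P$ satisfy
$s_\rho(z)\geq\eta$ for all $\rho$. Let $\alpha$ be an affine function
that is nonnegative on $P$, and let $h>0$ with $\alpha(z)\leq h$. Then $z$
lies in the convex hull of
\[
Y=\{y\in P\cap M;\;\alpha(y)\leq 2h/\eta\}.
\]
\end{prop}
\begin{proof}
Let $\gamma$ be any affine function that is nonnegative on $P$ and attains
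its minimum at the vertex $w$. The coordinates of $z-w$ in the basis of
primitive edge vectors at $w$ are among the numbers $s_\rho(z)$, so they
are at least $\eta$. Hence
\begin{equation}\label{eq:neighbour}
\gamma(w)\;\leq\;\gamma(w+e)\;\leq\;\gamma(z)/\eta
\end{equation}
for every primitive edge vector $e$ at $w$.

As $P\cap M$ is finite, a sufficiently small change of $\alpha$ and $h$
does not enlarge $Y$. So we may assume that $\alpha$ takes different
values at different vertices. Let $w_0$ be the vertex at which $\alpha$ is
minimal. We call a point $y\in P\cap M$ {\sl low} if
$\alpha(y)\leq h/\eta$, and we call a vertex $w$ {\sl good} if $w$ and all
the points $w+e$ in \eqref{eq:neighbour} are low. By \eqref{eq:neighbour}
with $\gamma=\alpha$, the vertex $w_0$ is good.

Suppose that $z\notin\conv Y$. Then there is an affine function $\phi$
with $\phi>0$ on $Y$ and $\phi(z)<0$. We choose it general, so that none
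of the functions $\gamma_\lambda=\phi+\lambda\alpha$ is constant on a
two-dimensional face. The minimum of $\gamma_\lambda$ on $P$ is continuous
and nondecreasing in $\lambda$. It is negative for $\lambda=0$, and for
large $\lambda$ it is attained at $w_0\in Y$ and is positive. So it
vanishes for some $\lambda_*>0$. As $\lambda$ decreases from $\infty$ to
$\lambda_*$, the minimum moves along an edge path $w_0,w_1,\ldots,w_r$.
Here the edge $[w_{j-1},w_j]$ minimises $\gamma_{\lambda_j}$ for some
$\lambda_j\geq\lambda_*$, and $\gamma_{\lambda_*}(w_r)=0$. In particular
$\phi(w_r)\leq0$, so $w_r\notin Y$. We obtain a contradiction by showing
that every $w_j$ is good.

Assume that $w_{j-1}$ is good. Put $\gamma=\gamma_{\lambda_j}$, which is
nonnegative on $P$, and let $f$ be the primitive vector pointing from
$w_{j-1}$ to $w_j$. Since $w_{j-1}$ and $w_{j-1}+f$ are low, a step
$\pm f$ changes $\alpha$ by at most $h/\eta$; it does not change $\gamma$.
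Consider a line parallel to $f$ on which $\gamma\leq\gamma(z)/\eta$.
Every point $y\in Y$ on this line is low, because
\[
\lambda_j\alpha(y)\;<\;\gamma(y)\;\leq\;\gamma(z)/\eta\;<\;
\lambda_jh/\eta\,.
\]
On the other hand, a point of $P$ obtained from a low point by a step
$\pm f$ lies in $Y$. Hence, if one lattice point of $P$ on such a line is
low, then all of them are.

By \eqref{eq:neighbour} this applies to the line through $w_{j-1}$, so
$w_j$ and $w_j-f$ are low. Let $e'\neq-f$ be another primitive edge vector
at $w_j$. The two-dimensional face spanned by $e'$ and $f$ has a primitive
edge vector $e\neq f$ at $w_{j-1}$, and smoothness gives $e'-e\in\Z f$.
So $w_j+e'$ lies on the line parallel to $f$ through the low point
$w_{j-1}+e$. Using \eqref{eq:neighbour} again, we see that $w_j+e'$ is
low. Thus $w_j$ is good.
\end{proof}

\medskip
\section{Centred decompositions}
\label{sec:centred}

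\subsection{Barycentres and caps}
From now on we use the constants
\[
\delta=\frac1{12d}\,,\qquad J=(48d^2)^d,\qquad
\Lambda=\frac J\delta\,,\qquad\eps=\frac\delta{8J}\,.
\]
The comparison in part (iii) of the next proposition is a variant of the
classical relation between caps and Macbeath regions (cf.\ \cite{ELR70}).

\begin{prop}\label{prop:centres}
Let $P_1,\ldots,P_k$ be ample polytopes and let $x\in P_1+\cdots+P_k$
satisfy $s_\rho(x)\geq k/2$ for all $\rho$. Then there are $\tau\in N_\R$
and $q_l\in P_l$ with $x=q_1+\cdots+q_k$ having the following properties.
Let $\sigma\in\Sigma$ be a maximal cone containing $\tau$, let
$e_1,\ldots,e_d$ be the basis of $M$ dual to its generators, let $w_l$ be
the vertex of $P_l$ corresponding to $\sigma$, and put
\[
C_l=\{p\in P_l;\;\langle p-w_l,\tau\rangle\leq2d\},\qquad B_l=C_l-C_l\,.
\]
Then for every $l$:
\begin{enumerate}[\rm(i)]
\item $\langle q_l-w_l,\tau\rangle\leq d$;
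\item $w_l+e_i\in C_l$ for $i=1,\ldots,d$;
\item $s(q_l)\geq\delta\,s(p)$ for all $p\in C_l$ and all affine functions
$s$ that are nonnegative on $P_l$;
\item $q_l+\delta B_l\subseteq P_l$, and $s_\rho(q_l)\geq\delta$ for all
$\rho$.
\end{enumerate}
\end{prop}
\begin{proof}
The point $x$ is interior to $P_1+\cdots+P_k$. Therefore the function
\[
\tau\;\mapsto\;\log\int_{P_1\times\cdots\times P_k}
\exp\bigl(-\langle p_1+\cdots+p_k-x,\tau\rangle\bigr)\,dp_1\cdots dp_k
\]
tends to infinity as $\tau$ does, and it has a minimum. At a minimum
$\tau$ the vanishing of the gradient says that $x=\sum_lq_l$, where $q_l$
is the barycentre of the probability measure $\nu_l$ on $P_l$ with density
proportional to $\exp(-\alpha_l)$, $\alpha_l(p)=\langle p-w_l,\tau\rangle$.

(i) Put $I(\lambda)=\int_{P_l}\exp(-\lambda\alpha_l)$. Then
$\lambda^dI(\lambda)$ is the integral of $\exp(-\alpha_l)$ over
$w_l+\lambda(P_l-w_l)$, so it is nondecreasing in $\lambda$. This gives
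$\alpha_l(q_l)=-I'(1)/I(1)\leq d$.

(ii) The coordinates of $x-\sum_lw_l$ in the basis $e_1,\ldots,e_d$ are at
least $k/2$, and the numbers $\langle e_i,\tau\rangle$ are nonnegative.
By (i) we have $\frac k2\langle e_i,\tau\rangle\leq kd$.

(iii) Let $t=1/(2d)$ and $P'=(1-t)P_l+tp\subseteq P_l$. The homothety
$P_l\to P'$ increases $\alpha_l$ by at most $t\alpha_l(p)\leq1$, so
$\nu_l(P')\geq(1-t)^d\exp(-1)\geq1/6$. On $P'$ we have $s\geq t\,s(p)$.
Hence $s(q_l)=\int s\,d\nu_l\geq t\,s(p)/6=\delta\,s(p)$.

(iv) For $p,p'\in C_l$ we have
$s_\rho(q_l+\delta(p-p'))\geq s_\rho(q_l)-\delta s_\rho(p')\geq0$.
Further, $s_\rho$ is a positive integer at one of the points
$w_l,w_l+e_1,\ldots,w_l+e_d$, so the last statement follows from (ii) and
(iii).
\end{proof}

\begin{con}[The centred decomposition]\label{con:centred}
Let $m$ be a lattice point of a sum $P_1+\cdots+P_k$ of ample polytopes
such that $s_\rho(m)\geq k/2$ for all $\rho$. We apply Proposition
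\ref{prop:centres} to $x=m$, and we translate each $P_l$ by $-w_l$ and $m$
by $-\sum_lw_l$. We use coordinates with respect to $e_1,\ldots,e_d$. Then
all $P_l$ lie in the positive orthant, $\tau$ is nonnegative on them, and
\[
0,e_1,\ldots,e_d\;\in\;C_l\;\subseteq\;B_l\,.
\]
We call the cap $C_l$ {\sl thin in direction $i$} if the $i$-th coordinate
is at most $\Lambda$ on $C_l$, and {\sl thick} if it is not thin in any
direction.
\end{con}

For the rest of this section we work in the situation of Construction
\ref{con:centred}.

\subsection{Lattice points in thick caps}

\begin{lemma}\label{le:thick}
If $C_l$ is thick, then there is a point $y\in C_l\cap M$ such that
$y+\eps B_l\subseteq P_l$.
\end{lemma}
\begin{proof}
By Proposition \ref{prop:centres}(iii) all coordinates of $q_l$ are at
least $\delta\Lambda=J$. Put $z=q_l/(2J)\in P_l$. Then $s_\rho(z)\geq1/2$
for all $\rho$. For the rays of $\sigma$ this is the bound on the
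coordinates, and for the other rays it follows from $s_\rho(0)\geq1$.
We apply Proposition \ref{prop:centres} to the single polytope $P_l$ and
the point $z$. By (ii) and (iv) there is a basis $f_1,\ldots,f_d$ of $M$
with $z\pm\delta f_i\in P_l$.

By Dirichlet's theorem on simultaneous approximation, there are an integer
$j$ with $1\leq j\leq J$ and a point $y\in M$ such that the coordinates of
$y-jz$ in the basis $f_1,\ldots,f_d$ have absolute value at most
$1/(48d^2)=\delta/(4d)$. Let $s$ be an affine function that is nonnegative
on $P_l$. Adding $f_i$ changes $s$ by at most $s(z)/\delta$, so
\[
|s(y)-s(jz)|\;\leq\;s(z)/4\,.
\]
We have $jz=\lambda q_l$ with $1/(2J)\leq\lambda\leq1/2$, and therefore
$s(jz)=(1-\lambda)s(0)+\lambda s(q_l)\geq s(z)/2$. It follows that
\[
s(y)\;\geq\;s(z)/4\;\geq\;s(q_l)/(8J)\;\geq\;\eps\,s(p)
\qquad\textit{for all}\;\;p\in C_l\,.
\]
As in the proof of Proposition \ref{prop:centres}(iv), this gives
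$y+\eps B_l\subseteq P_l$. Finally, taking $s=\langle\,\cdot\,,\tau\rangle$
we get $\langle y,\tau\rangle\leq\langle q_l,\tau\rangle\leq d$, so
$y\in C_l$.
\end{proof}

\subsection{Approximate decompositions}
The bodies $B_l$ may differ arbitrarily in size and shape. We compare them
by means of the following notion.

\begin{defi}
A {\sl block} is a nonempty set $g$ of at most $d$ indices. It
{\sl dominates} a set $B\subset M_\R$ if $B\subseteq d\sum_{j\in g}B_j$.
\end{defi}

\begin{lemma}\label{le:blocks}
Any set of more than $dG$ indices contains $G$ pairwise disjoint blocks
each of which dominates $B_l$ for all the indices $l$ of the set that lie
in none of these blocks.
\end{lemma}
\begin{proof}
We use the standard construction of a barycentric spanner (cf.\
\cite{AK08}). In the union of the bodies $B_l$ in question, choose $d$
vectors whose determinant has maximal absolute value. By Cramer's rule,
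every vector of the union is a linear combination of them with
coefficients in $[-1,1]$. Choose for each of the $d$ vectors a body that
contains it. The indices of these bodies form a block that dominates all
the $B_l$. Remove this block and repeat.
\end{proof}

In the next proposition, lattice points are prescribed for some of the
summands. The bound on the error depends neither on their number nor
on $k$.

\begin{prop}\label{prop:approx}
Let $T\subset\{1,\ldots,k\}$ be a nonempty set whose complement $S$
contains $24d^2|T|$ pairwise disjoint blocks, each of which dominates
$B_l$ for all $l\in T$. Let $y_l\in C_l\cap M$ be given for $l\in T$, and
let $R$ be a convex combination of the polytopes $P_l$, $l\in T$. Then
there are $y_l\in P_l\cap M$ for $l\in S$ such that
$r=m-y_1-\cdots-y_k$ satisfies
\[
r\in d^5R\qquad\textit{and}\qquad\langle r,\tau\rangle\leq96d^3.
\]
\end{prop}
\begin{proof}
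For $l\in T$ we divide the vector $q_l-y_l\in B_l$ into $24d^2$ equal
parts, and we assign a different block $g\subseteq S$ to each of the
$24d^2|T|$ parts. The part assigned to $g$ lies in
$\frac\delta2\sum_{j\in g}B_j$. Thus
\[
m-\sum_{l\in T}y_l=\sum_{l\in S}q_l'\qquad\textit{with}\quad
q_l'\in q_l+\tfrac\delta2B_l\,.
\]
By Proposition \ref{prop:centres} we have
$s_\rho(q_l')\geq s_\rho(q_l)/2\geq\delta/2$ for all $\rho$, and
$\langle q_l',\tau\rangle\leq2d$. Proposition \ref{prop:hull}, applied
with $\eta=\delta/2$ and $h=2d$, shows that $q_l'$ lies in the convex hull
of
\[
Y_l=\{y\in P_l\cap M;\;\langle y,\tau\rangle\leq96d^2\}.
\]

The Shapley-Folkman lemma \cite{St69} states that a point of a sum of
convex hulls $\sum_l\conv Y_l$ in $\R^d$ can be written as $\sum_lp_l$
with $p_l\in\conv Y_l$ for all $l$ and $p_l\in Y_l$ for all but at most
$d$ indices. We write $\sum_{l\in S}q_l'$ in this way and put $y_l=p_l$
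whenever $p_l\in Y_l$. For the remaining indices we use $0\in R$ and Lemma
\ref{le:cover} to find $y_l\in P_l\cap M$ with $p_l-y_l\in d^4R$. Since
$\langle y_l,\tau\rangle\geq0$, we also have
$\langle p_l-y_l,\tau\rangle\leq96d^2$. The vector $r$ is the sum of these
at most $d$ differences.
\end{proof}

\medskip
\section{The multiplication map}
\label{sec:mult}

\subsection{Removing the error}
A lattice point as in Lemma \ref{le:thick} can be moved by any vector of
$\eps B_l\cap M$ without leaving $P_l$. We show that a bounded number of
such moves, together with a bounded number of steps $\pm e_i$, produce
every lattice vector in a given multiple of a dominated body. The argument
is in the spirit of the covering arguments of additive combinatorics.

\begin{lemma}\label{le:exact}
Let $A>0$ and put $n=\bigl(1+\lceil4d(A+2d)/\eps\rceil\bigr)^{d^2}$.
Let $B$ and $B_1,B_2,\ldots$ be convex bodies in $M_\R$ that are symmetric
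about $0$ and contain the basis $e_1,\ldots,e_d$ of $M$. Let $U$ be the
union of $n^2(n+1)$ pairwise disjoint blocks that dominate $B$. Then every
$r\in AB\cap M$ can be written as
\[
r=\sum_{l\in U}z_l+\sum_{i=1}^dc_ie_i\qquad\textit{with}\quad
z_l\in\eps B_l\cap M,\quad c_i\in\Z,\quad|c_i|\leq2n\,.
\]
\end{lemma}
\begin{proof}
The cube $[-1,1]^d$ is contained in $dB$ and in each $dB_l$. Let
$V=(A+d)B\cap M$. Following the segment from $0$ to $r$ and rounding down
the coordinates, one coordinate at a time, we can join $0$ to $r$ inside
$V$ by steps $\pm e_i$.

Each of the blocks $g$ gives a colouring of $V$ as follows. A point
$u\in V$ is a sum of vectors in $d(A+d)B_l$, $l\in g$. We round all but one
of these vectors to lattice points and correct the last one. This changes
each coordinate by at most $d/2$, so
\[
u=\sum_{l\in g}u_l\qquad\textit{with}\quad u_l\in A'B_l\cap M,\quad
A'=d(A+2d)\,.
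\]
We fix one such expression for every $u$. By the usual volume argument,
$A'B_l$ is covered by at most $(1+4A'/\eps)^d$ translates of
$\frac\eps2B_l$. The colour of $u$ records for each $l\in g$ one translate
that contains $u_l$. There are at most $n$ colours, and if $u,u'$ have the
same colour, then
\begin{equation}\label{eq:colour}
u-u'\;\in\;\sum_{l\in g}(\eps B_l\cap M)\,.
\end{equation}

We define a graph on $V$ by joining two distinct points if they differ by
some $\pm e_i$, or if they have the same colour for at least $2n$ blocks.
Among any $n+1$ points of $V$ two are joined. Indeed, each of the
$2n\binom{n+1}2$ blocks gives the same colour to one of the
$\binom{n+1}2$ pairs.

Let $0=u^{(0)},\ldots,u^{(j)}=r$ be a shortest path in this graph. No two
of the points $u^{(0)},u^{(2)},u^{(4)},\ldots$ are joined, so $j<2n$.
Hence we can assign pairwise different blocks to those edges of the path
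that are not steps $\pm e_i$, in such a way that \eqref{eq:colour} holds
for each edge and its block. Summing along the path, and putting $z_l=0$
on the unused blocks, we obtain the statement.
\end{proof}

\subsection{Surjectivity of the multiplication map}
Let $n=n(d)$ be the number given by Lemma \ref{le:exact} for $A=48d^5$.
We put $\kappa(0)=1$ and define, for $d\geq1$,
\begin{align*}
\theta(d)&=49d^5\Lambda+d^4+\kappa(d-1)+dn^2(n+1)+4dn\,,\\
\kappa(d)&=26d^3\,\theta(d)\,.
\end{align*}
The function $\kappa$ is increasing, and
$d\leq\kappa(d)\leq(2d)^{cd^3}$ for $d\geq1$ with an absolute
constant~$c$.

\begin{thm}\label{thm:main}
Let $X$ be a smooth projective toric variety of dimension $d$ over a
field, and let $L_1,\ldots,L_k$ be ample line bundles on $X$ with
$k\geq\kappa(d)$. Then the multiplication map
\[
H^0(X,L_1)\otimes\cdots\otimes H^0(X,L_k)\;\to\;
H^0(X,L_1\otimes\cdots\otimes L_k)
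\]
is surjective. Equivalently, for ample polytopes $P_1,\ldots,P_k$ every
lattice point of $P_1+\cdots+P_k$ is decomposable.
\end{thm}
\begin{proof}
The two statements are equivalent because the lattice points of $P_D$
index a basis of $H^0(X,\O_X(D))$ consisting of characters. We prove the
second one by induction on $d$, the case $d=0$ being trivial. Proposition
\ref{prop:facet} and the induction hypothesis for $D_\rho$ give the
following.

\smallskip

$(*)$ {\it A lattice point $m'$ of a sum of $k'$ ample polytopes is
decomposable if $s_\rho(m')\leq k'-d^4-\kappa(d-1)$ for some ray $\rho$.}

\smallskip

Let $m$ be a lattice point of $P_1+\cdots+P_k$ and write
$\theta=\theta(d)$. As $k/2\geq\theta$, we may assume by $(*)$ that
$s_\rho(m)\geq k/2$ for all $\rho$. So we are in the situation of
Construction \ref{con:centred}.

By Lemma \ref{le:blocks} we can set aside $24d^2\theta$ pairwise disjoint
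blocks that dominate $B_l$ for all remaining indices $l$. At least
$2d^3\theta\geq(d+1)\theta$ indices remain. Among them we find a set $T$
of $\theta$ indices such that the caps $C_l$, $l\in T$, are either all thin
in one direction $i$ or all thick. Proposition \ref{prop:approx} applies
to $T$ and its complement $S$.

\smallskip

(1) {\it The caps are thin in direction $i$.}
We apply Proposition \ref{prop:approx} with $y_l=0$ for $l\in T$ and with
$R=\frac1\theta\sum_{l\in T}P_l$. Since $0\in R$ and $\theta\geq d^5$, the
resulting lattice point $r=m-\sum_{l\in S}y_l$ lies in $\sum_{l\in T}P_l$.

Let $\rho$ be the ray of $\sigma$ for which
$\langle\,\cdot\,,v_\rho\rangle$ is the $i$-th coordinate. If $l\in T$ and
$p\in P_l$, then $p/(1+\langle p,\tau\rangle/(2d))$ lies in $C_l$, and hence
\[
\langle p,v_\rho\rangle\;\leq\;
\Lambda\Bigl(1+\frac{\langle p,\tau\rangle}{2d}\Bigr)\,.
\]
This inequality is affine in $p$, so it holds on $R$. Applying it to
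$r/d^5$ we obtain
\[
s_\rho(r)=\langle r,v_\rho\rangle\;\leq\;\Lambda(d^5+48d^2)\;\leq\;
49d^5\Lambda\;\leq\;\theta-d^4-\kappa(d-1)\,.
\]
By $(*)$ the point $r$ of $\sum_{l\in T}P_l$ is decomposable, and so
is $m$.

\smallskip

(2) {\it The caps are thick.}
By Lemma \ref{le:blocks} the set $T$ contains $n^2(n+1)$ pairwise disjoint
blocks, with union $U$, that dominate $B_l$ for all $l\in T\setminus U$.
We have $|T\setminus U|\geq4dn$. In $T\setminus U$ we choose pairwise
disjoint sets $T_1^+,T_1^-,\ldots,T_d^+,T_d^-$ of $2n$ indices each, and we
fix any index $j\in T\setminus U$.

For $l\in U$ let $y_l$ be the point given by Lemma \ref{le:thick}. For
$l\in T_i^-$ put $y_l=e_i$, and for all other $l\in T$ put $y_l=0$. We
apply Proposition \ref{prop:approx} with $R=P_j$. The resulting error
$r=m-\sum_ly_l$ satisfies $r/(48d^5)\in P_j$ and
$\langle r/(48d^5),\tau\rangle\leq2d$, so it lies in
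$48d^5C_j\subseteq48d^5B_j$. By Lemma \ref{le:exact} with $B=B_j$,
\[
r=\sum_{l\in U}z_l+\sum_{i=1}^dc_ie_i\,,\qquad
z_l\in\eps B_l\cap M,\quad|c_i|\leq2n\,.
\]
For $l\in U$ we replace $y_l$ by $y_l+z_l$, which is again a lattice point
of $P_l$. If $c_i>0$, we replace $0$ by $e_i$ for $c_i$ indices of $T_i^+$.
If $c_i<0$, we replace $e_i$ by $0$ for $|c_i|$ indices of $T_i^-$. The
lattice points obtained in this way have sum $m$.
\end{proof}

\begin{rem}
The multiplication map remains surjective if arbitrarily many nef line
bundles are added to the $k\geq\kappa(d)$ ample ones. Indeed, as
$k\geq d^4$, Lemma \ref{le:cover} applied to the average $R$ of
$P_1,\ldots,P_k$ splits off a lattice point from each nef summand.
\end{rem}

\begin{ex}
Neither ampleness nor smoothness can be omitted.

(1) Let $\alpha,\beta$ be orthogonal long roots of the root system $B_2$.
The corresponding projections $X(B_2)\to\P^1$ of \cite{BB11} are given by
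nef line bundles with polytopes $[0,\alpha]$ and $[0,\beta]$. For all
$a,b\geq1$ the short root $(\alpha+\beta)/2$ is a lattice point of the sum
of $a$ copies of $[0,\alpha]$ and $b$ copies of $[0,\beta]$, and it is not
decomposable.

(2) By \cite[Section 3]{BDGM15} there are very ample three-dimensional
lattice polytopes $P$ for which $kP$ contains a lattice point that is not
a sum of $k$ lattice points of $P$, with $k$ arbitrarily large.
\end{ex}

\subsection{Equations, regularity and products of ideals}
\label{subsec:appl}
Ample line bundles $L_1,\ldots,L_r$ embed $X$ into the product of the
projective spaces of their sections. The multihomogeneous ideal $I$ of
this embedding is the kernel of the natural map
\[\textstyle
\mathcal S=\Sym\bigl(\bigoplus_{i=1}^rH^0(X,L_i)\bigr)\;\to\;
\mathcal R=\bigoplus_{a\in\Z_{\geq0}^r}
H^0(X,L_1^{a_1}\otimes\cdots\otimes L_r^{a_r})\,.
\]
We grade both rings by the total degree, and we write $\reg$ for the
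Castelnuovo-Mumford regularity of graded $\mathcal S$-modules.

\begin{cor}\label{cor:reg}
For any number of ample line bundles on a smooth projective toric variety
of dimension $d$ we have $\reg I\leq\kappa(d)+1$. In particular, $I$ is
generated in total degree at most $\kappa(d)+1$.
\end{cor}
\begin{proof}
The ring $\mathcal R$ is the semigroup algebra of the lattice points in
the cone $\{(x,a);\;a\in\R_{\geq0}^r,\;x\in\sum_ia_iP_i\}$, and it is finite
over $\mathcal S$. By the theorems of Hochster and Danilov-Stanley
\cite[Thm.\ 6.3.5]{BH}, it is Cohen-Macaulay of dimension $d+r$ and its
canonical module is spanned by the interior lattice points of the cone.
These have total degree at least $r$. So the only nonzero local cohomology
module of $\mathcal R$, in cohomological degree $d+r$, is concentrated in
degrees at most $-r$, and $\reg\mathcal R\leq d$. By Theorem
\ref{thm:main} the cokernel of $\mathcal S/I\to\mathcal R$ vanishes in all
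degrees at least $\kappa(d)$. Hence
$\reg\mathcal S/I\leq\max\{d,\kappa(d)\}=\kappa(d)$.
\end{proof}

Because this bound is independent of $r$, it also applies to varieties of
unbounded dimension. The {\sl degree} of a $d$-dimensional lattice polytope
$P$ is $s=d+1-c$, where the {\sl codegree} $c$ is the least positive integer
such that $cP$ has an interior lattice point. For the embedding defined by
an ample polytope, $s$ is the regularity of the sheaf $\O_X$ (see
\cite[Section 4]{Tr17}).

\begin{cor}
Let $X$ be a smooth projective toric variety of any dimension, embedded by
the complete linear system of an ample line bundle whose polytope $P$ has
degree $s$. Then the homogeneous ideal of $X$ has regularity at most
$\kappa(2s)+1$.
\end{cor}
\begin{proof}
If $d=\dim X\leq2s$, this is Corollary \ref{cor:reg} for $r=1$. Otherwise
$c\geq(d+3)/2$. By the theorem of Dickenstein and Nill \cite{DN10}, a
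smooth polytope with this property is the Cayley sum of $c$ lattice
polytopes of dimension $s$ with the same normal fan. These polytopes are
faces of $P$, so their fan is smooth, and the ideal of $X$ is the
multihomogeneous ideal of the corresponding $c$ ample line bundles. By
Corollary \ref{cor:reg} its regularity is at most $\kappa(s)+1$.
\end{proof}

By a theorem of Zariski \cite[App.\ 5]{ZS}, products of integrally closed
ideals in a two-dimensional regular local ring are integrally closed. In
higher dimensions this fails even for monomial ideals. Theorem
\ref{thm:main} gives the following substitute.

\begin{cor}
Let $I_1,\ldots,I_k$ be integrally closed monomial ideals of finite
colength in a polynomial ring in $d$ variables over a field. Assume that
their Newton polyhedra have the same normal fan and that this fan is
smooth. If $k\geq\kappa(d)$, then $I_1\cdots I_k$ is integrally closed.
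\end{cor}
\begin{proof}
Let $\Gamma_l\subseteq\R_{\geq0}^d$ be the Newton polyhedron of $I_l$. We
have to show that every lattice point $m$ of $\Gamma_1+\cdots+\Gamma_k$ is
a sum of lattice points of the $\Gamma_l$. The unbounded edges of
$\Gamma_l$ lie on the coordinate axes. Therefore, for a large integer $b$,
the sets $P_l=\{x\in\Gamma_l;\;x_1+\cdots+x_d\leq b\}$ are lattice
polytopes with a common smooth normal fan, and $m\in P_1+\cdots+P_k$. Now
Theorem \ref{thm:main} applies.
\end{proof}

\end{document}
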